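\documentclass{amsart}
\usepackage[all]{xy}
\usepackage{amssymb,booktabs}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title[Growth of the stable stems]
{The growth rate of the stable homotopy groups of spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the total $p$-rank of the first $n$ stable stems grows like
$\exp(\Theta((\log n)^3))$ at every prime $p$, as conjectured by Burklund.
The same holds for every non-zero finite $p$-local spectrum.  The lower
bound comes from a count of intercepts in a spectral sequence built from
the homology of a triple loop space.
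\end{abstract}

\maketitle

\section{Introduction}

This article determines how fast the stable homotopy groups of spheres
grow, up to a constant factor in the exponent.  Fix a prime $p$, and let
$R(n)$ be the sum of the $p$-ranks of the stable stems in dimensions $0$
through $n$.  Burklund \cite{Bur22} proved that $\log R(n) = O((\log n)^3)$
and conjectured that this is the true order of growth.  We prove his
conjecture at every prime.

In precise terms, Theorem~\ref{thm:main} says that
\[
\log_p R(n) \geq \frac{2}{75} (\log_p n)^3
 - O\bigl((\log n)^2 \log\log n\bigr).
\]
It gives the same estimate for the homotopy groups of any non-zero finite
$p$-local spectrum.

Burklund obtained a lower bound with this leading term conditionally, from
the failure of the telescope conjecture in the strong form predicted by
Mahowald, Ravenel, and Shick \cite{MRS01}.  The unconditional results are
much weaker.  The disproof of the telescope conjecture \cite{BHLS23} came
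with the announcement that the average rank of the stable stems is
unbounded.  To our knowledge, no earlier lower bound for $R(n)$ exceeds
every polynomial.  Our proof makes no use of periodic homotopy groups.

The main tool is a spectral sequence that starts from the homology of
$\Omega^3 S^{q+1}$, where $q = 2p^t$, and converges to the homotopy of a
Thom spectrum $y(t)$.  We call it the weight spectral sequence.

\subsection*{Intercepts}

Our method resembles the construction of the $\mathbb{C}$-motivic
elements $e_0 g^{2^n-1}$ by Isaksen, Kong, Li, Ruan, and Zhu
\cite{IKLRZ25}.  Their argument has two steps.  First, they sort the
$E_1$-page of the Burklund--Xu spectral sequence \cite{BX23} by distance
from a line, the $v_1$-intercept, and find that their classes have no
possible targets.  Second, they exclude incoming differentials by mapping
to a simpler spectral sequence that can be computed outright.  Since the
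intercept rather than the stem controls the argument, it applies to a
family whose stems grow geometrically.

We carry out two similar steps in the weight spectral sequence.  A homology
class of $\Omega^3 S^{q+1}$ with Snaith weight $w$ and degree $d$ has
\emph{intercept} $wq-d$.  This number lies between $0$ and $2w$, while every
differential raises it by more than $q$.  So there are no differentials in
weights up to $q/2$.  To reach higher weights, we smash $y(t)$ with a
skeleton of the Eilenberg--Mac Lane spectrum.  The bound on intercepts then
shows that our classes are permanent cycles and that only short
differentials can hit them.  Short differentials are controlled by
comparison to the Serre spectral sequence of a path fibration.

\subsection*{The spectra \texorpdfstring{$y(t)$}{y(t)}}

The spectra $y(t)$ and their relation to triple loop spaces are studied in
\cite{MRS01}.  Spectral sequences obtained by filtering a free algebra by
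weight are due to Hill and Lawson \cite{HL21}, and Ravenel \cite{Rav22}
describes their application to $y(t)$.  We claim no novelty for the
spectral sequence itself.

The link to the sphere is a counting argument from \cite{Bur22}.  The
spectrum $y(t)$ has at most $\exp(O((\log n)^2))$ cells through dimension
$n$.  If its homotopy has rank $\exp(c (\log n)^3)$ in that range, then the
rank must come from the stable stems.  Our contribution is to produce that
many homotopy classes in $y(t)$, after smashing with a small finite complex.

\subsection*{Orders of stable stems}

On the evidence of low-dimensional computations, Isaksen, Wang, and Xu
\cite{IWX20} conjectured that the logarithm of the product of the orders of
the first $n$ two-primary stable stems is asymptotic to a constant multiple
of $n^2$.  Our theorem shows that this logarithm outgrows every power of
$n$, so that conjecture is false.  A similar conclusion holds for the groups
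of exotic spheres.  See Corollary~\ref{cor:orders}.

\subsection*{Notation}

All spectra are $p$-local.  We write $S$ for the sphere, $H$ for $H\F_p$,
and $H_*$ for mod $p$ homology.  A spectrum is $k$-connective if its
homotopy vanishes in degrees less than $k$.  The rank of a finitely
generated $\Z_{(p)}$-module $A$ is $\dim A/pA$.  For a bounded below
spectrum $X$ of finite type, let
\[
R_X(n) = \sum_{d \leq n} \rank \pi_d X,
\]
so $R(n) = R_S(n)$.  Implied constants may depend on $p$ and on $X$.

\section{Analysis of the weight spectral sequence}

\begin{lemma}
\label{lem:cells}
Let $X$ and $Z$ be $0$-connective spectra of finite type.  Then
\[
R_{X \wedge Z}(n) \leq R_X(n) \cdot \sum_{i \leq n} \dim H_i Z.
\]
\end{lemma}

\begin{proof}
Rank does not increase on passing to a submodule or a quotient, and it is
subadditive in extensions.  Give $Z$ a minimal cell structure, with
$\dim H_i Z$ cells of dimension $i$.  The map
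$\pi_d(X \wedge Z^{(n)}) \to \pi_d(X \wedge Z)$ is onto for $d \leq n$.
Build the skeleton $Z^{(n)}$ one cell at a time.  By the long exact
sequence in homotopy, a cell of dimension $i$ adds at most
$R_X(n-i) \leq R_X(n)$ to the total rank.
\end{proof}

Fix $t \geq 1$, and put
\[
q = 2p^t, \qquad B = \Omega^2 S^{q+1}, \qquad
G = \Omega B = \Omega^3 S^{q+1}, \qquad \Lambda = \Sigma^\infty_+ G.
\]
Looping the $p^t$-th James--Hopf invariant gives a map
$\Omega^2 S^3 \to B$.  Its homotopy fiber is $p$-locally
$\Omega J_{p^t-1} S^2$.  We recall the theorem of Mahowald and Hopkins,
together with the definition of $y(t)$.

\begin{prop}[\cite{Mah77}, {\cite[Section 3]{MRS01}}]
\label{prop:Thom}
There is a $p$-local stable spherical fibration over $\Omega^2 S^3$ with
Thom spectrum $H$.  Let $y(t)$ be the Thom spectrum of its pullback to the
homotopy fiber of $\Omega^2 S^3 \to B$.  Then $y(t)$ is $0$-connective and of
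finite type, and $H_* y(t) \to H_* H$ is injective.
\end{prop}

We regard $S$ and $H$ as $\Lambda$-modules through the augmentation
$\Lambda \to S$.

\begin{lemma}
\label{lem:module}
The spectrum $y(t)$ is a right $\Lambda$-module with
$y(t) \otimes_\Lambda S \simeq H$.  There are $\Lambda$-module maps
$\Lambda \to y(t) \to H$ whose composite sends $1$ to $1$.
\end{lemma}

\begin{proof}
A Thom spectrum is the colimit of a local system of spheres.  Take the left
Kan extension of the local system on $\Omega^2 S^3$ along the map to $B$.
The result is a local system on $B$ with fiber $y(t)$ and colimit $H$.
Since $B$ is connected, local systems on $B$ are the same as
$\Lambda$-modules, and the colimit is $- \otimes_\Lambda S$.  The first map
is the linear extension of the unit $S \to y(t)$.  The second is the
natural map $y(t) \to y(t) \otimes_\Lambda S$.
\end{proof}

By May's approximation theorem \cite{May72}, $\Lambda$ is the free
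$E_3$-algebra on the spectrum $S^{q-2}$.  In particular, it is a graded
associative algebra
\[
\Lambda = \bigvee_{w \geq 0} D_w,
\]
with $D_0 = S$, and the augmentation is the projection to $D_0$.  The $D_w$
are the summands of the Snaith splitting \cite{Sna74}.  A class in
$H_d D_w$ has \emph{weight} $w$ and \emph{intercept} $wq-d$.

The next statement is the classical computation of $H_* G$, in the form in
which it is proved.  See \cite{KA56} for $p=2$, and see \cite{DL62} and
\cite[Part III]{CLM76} for odd $p$.

\begin{prop}
\label{prop:Serre}
The algebra $H_* G$ is the tensor product of polynomial and exterior
algebras on the generators in Table~\ref{table:generators}.  The homology
Serre spectral sequence of the path fibration over $B$ is additively a
tensor product of elementary spectral sequences, compatibly with this
decomposition of $H_* G$.  The factors have the following two forms.
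\begin{enumerate}
\item $E[z] \otimes \F_p[u]$, in which $z$ transgresses to $u$.  There is
one such factor for each generator $u = u_{i,j}$ or $u = u_i$.
\item $\F_p[z]/z^p \otimes E[e] \otimes \F_p[b]$, in which $z$ transgresses
to $e$, and the Kudo differential takes $z^{p-1} e$ to a unit multiple of
$b$.  There is one such factor for each pair $(e,b) = (e_{i,j}, b_{i,j})$.
\end{enumerate}
\end{prop}

\begin{table}[ht]
\caption{Generators of $H_* G$.  A generator of weight $w$ and intercept
$\ell$ has degree $d = wq - \ell$.  The last column gives the length of the
Serre differential that hits it.}
\label{table:generators}
\begin{tabular}{llllll}
\toprule
prime & generator & type & weight & intercept & length \\
\midrule
$2$ & $u_{i,j}$ $(i,j \geq 0)$ & polynomial & $2^{i+j}$ & $2^j+1$
  & $d+1$ \\
odd & $u_i$ $(i \geq 0)$ & polynomial & $p^i$ & $2$ & $d+1$ \\
odd & $e_{i,j}$ $(i \geq 1,\ j \geq 0)$ & exterior & $p^{i+j}$ & $2p^j+1$
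  & $d+1$ \\
odd & $b_{i,j}$ $(i \geq 1,\ j \geq 0)$ & polynomial & $p^{i+j+1}$
  & $2p^{j+1}+2$ & $\frac{p-1}{p}(d+2)$ \\
\bottomrule
\end{tabular}
\end{table}

\begin{lemma}
\label{lem:intercept}
The homology of $D_w$ is concentrated in degrees $d$ with
$w(q-2) \leq d \leq wq$, and $D_w$ is $w(q-2)$-connective.
\end{lemma}

\begin{proof}
The intercept of each generator in Table~\ref{table:generators} lies
between zero and twice its weight.  Weight and intercept are additive under
products.  The last claim follows from the Hurewicz theorem, since $D_w$ is
bounded below and of finite type.
\end{proof}

Choose a CW structure on $B$ with a single vertex.  For $k \geq 2$, let
$\Phi_k$ be the part of the path space that lies over the $k$-skeleton.  It
is a $(k-1)$-connected space with a right $G$-action, and the inclusion of
the fiber $G \to \Phi_k$ is equivariant.

\begin{lemma}
\label{lem:Phi}
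The map $H_* G \to H_* \Phi_k$ is injective on the subalgebra generated by
the polynomial generators of degree at least $2k$.
\end{lemma}

\begin{proof}
The kernel consists of the classes that are hit by Serre differentials of
length at most $k$.  By Proposition~\ref{prop:Serre}, this is the ideal
generated by those generators that are themselves hit by such
differentials.  According to Table~\ref{table:generators}, a generator of
degree $d$ is hit by a differential of length greater than $d/2$.
\end{proof}

We now define the weight filtration.  Let
$\Lambda_{\geq j} = \bigvee_{w \geq j} D_w$, which is a left
$\Lambda$-module.  For a right $\Lambda$-module $N$, put
\[
N^j = N \otimes_\Lambda \Lambda_{\geq j},
\]
so that $N^0 = N$.  The graded module
$\Lambda_{\geq j}/\Lambda_{\geq j+1}$ is concentrated in one weight, so
$\Lambda$ acts on it through the augmentation.  Therefore
\begin{equation}
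\label{eq:layers}
N^j / N^{j+1} \simeq (N \otimes_\Lambda S) \wedge D_j.
\end{equation}
The weight spectral sequence for $N$ is the homotopy spectral sequence of
this filtration.  For $N = y(t)$, its $E_1$-page is $H_* G$ by
Lemma~\ref{lem:module}.

\begin{remark}
\label{rem:collapse}
In the spectral sequence for $y(t)$, a $d_r$ differential raises weight by
$r$ and lowers degree by one.  So it raises the intercept by $rq+1$.  By
Lemma~\ref{lem:intercept}, its target must have weight greater than $q/2$.
It follows that $\pi_d y(t)$ and $H_d G$ have the same order for
$d \leq q(q-2)/2$.  The lemmas below extend a large part of this conclusion
to higher degrees.
\end{remark}

Let $X$ be a finite $0$-connective spectrum with $H_0 X \neq 0$.  By the
Hurewicz theorem, there are maps $S \to X \to H$ whose composite is the
unit.  Fix an integer $W \geq 1$ such that $H_i X = 0$ for $i > W$.  Let $F$
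be the $2W$-skeleton of a minimal cell structure on $H$.  Define right
$\Lambda$-modules
\[
M = X \wedge F \wedge y(t), \qquad K = H \wedge (\Phi_{6W})_+ .
\]
They fit into a diagram of $\Lambda$-modules
\begin{equation}
\label{eq:square}
\vcenter{\xymatrix{
F \wedge \Lambda \ar[r] \ar[d] & M \ar[d] \\
K \ar[r] & H.
}}
\end{equation}
The top map is induced by $S \to X$ and $\Lambda \to y(t)$.  The left map is
induced by $F \to H$ and $G \to \Phi_{6W}$.  The bottom map collapses
$\Phi_{6W}$ to a point.  The right map is
$X \wedge F \wedge y(t) \to H \wedge H \wedge H \to H$.  The diagram commutes
up to a homotopy of module maps, because both composites are the linear
extension of the inclusion $F \to H$.

In the next three lemmas, $d$ is an integer with $0 \leq d \leq W(q-2)$, and
$j$ is the least non-negative integer such that $jq \geq d - 3W$.  Note that
$j \leq W$.  The first lemma says that the classes in $H_d G$ become
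permanent cycles after smashing with $F$.

\begin{lemma}
\label{lem:cycles}
The composite
$\pi_d(F \wedge \Lambda_{\geq j}) \to H_d \Lambda_{\geq j} \to H_d G$ is onto.
\end{lemma}

\begin{proof}
Suppose that $H_d D_w \neq 0$.  Then $w(q-2) \leq d \leq wq$ by
Lemma~\ref{lem:intercept}, so $j \leq w \leq W$.  It suffices to show that
$\pi_d(F \wedge D_w) \to H_d D_w$ is onto.  The cofiber $H/F$ is
$(2W+1)$-connective, so $(H/F) \wedge D_w$ is $(2W+1+w(q-2))$-connective.
Since $d \leq wq \leq 2W + w(q-2)$, its homotopy vanishes in degree $d$.
\end{proof}

The second lemma says that no differential from weight less than $j$ can hit
these classes.

\begin{lemma}
\label{lem:long}
The map $\pi_d M^j \to \pi_d M$ is injective.
\end{lemma}

\begin{proof}
There is nothing to prove if $j = 0$.  Otherwise $(j-1)q < d - 3W$.  By
\eqref{eq:layers} and Lemma~\ref{lem:module}, the spectrum $M/M^j$ has a
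finite filtration with quotients $X \wedge F \wedge H \wedge D_i$ for
$0 \leq i < j$.  The homotopy of such a quotient is
$H_*(X \wedge F \wedge D_i)$.  By Lemma~\ref{lem:intercept}, it is
concentrated in degrees at most
\[
W + 2W + (j-1)q < d.
\]
Hence $\pi_{d+1}(M/M^j) = 0$.
\end{proof}

The third lemma allows us to study the remaining differentials in $K$.

\begin{lemma}
\label{lem:short}
The map $\pi_d K^j \to \pi_d H^j$ is injective.
\end{lemma}

\begin{proof}
Let $C$ be the cofiber of $K \to H$.  It is $(6W+1)$-connective because
$\Phi_{6W}$ is $(6W-1)$-connected.  The algebra $\Lambda$ is $0$-connective,
and $\Lambda_{\geq j}$ is $j(q-2)$-connective.  So
$C^j = C \otimes_\Lambda \Lambda_{\geq j}$ is $(6W+1+j(q-2))$-connective.  We
have
\[
j(q-2) = jq - 2j \geq d - 5W.
\]
Therefore $C^j$ is $(d+2)$-connective, and $\pi_{d+1} C^j = 0$.
\end{proof}

\begin{prop}
\label{prop:subquotient}
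For $0 \leq d \leq W(q-2)$, the image of $H_d G \to H_d \Phi_{6W}$ is a
subquotient of $\pi_d(X \wedge F \wedge y(t))$.
\end{prop}

\begin{proof}
Apply $(-)^j$ to diagram \eqref{eq:square}, and note that
$(F \wedge \Lambda)^j = F \wedge \Lambda_{\geq j}$.  Consider the composites
\begin{align*}
\alpha &: \pi_d(F \wedge \Lambda_{\geq j}) \to \pi_d M^j \to \pi_d M, \\
\beta &: \pi_d(F \wedge \Lambda_{\geq j}) \to \pi_d K^j \to \pi_d K
  = H_d \Phi_{6W}.
\end{align*}
Suppose that $\alpha(x) = 0$.  By Lemma~\ref{lem:long}, $x$ maps to zero in
$\pi_d M^j$, and therefore also in $\pi_d H^j$.  By Lemma~\ref{lem:short},
$x$ maps to zero in $\pi_d K^j$.  So $\beta(x) = 0$.

This shows that the image of $\beta$ is a quotient of the image of $\alpha$.
By naturality, $\beta$ is the map of Lemma~\ref{lem:cycles} followed by
$H_d G \to H_d \Phi_{6W}$.  That lemma identifies the image of $\beta$ with
the image of $H_d G$.
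\end{proof}

It remains to count monomials.

\begin{lemma}
\label{lem:count}
Let $s \geq t \geq 4$ and $W = p^s$.  Then
\[
\log_p R_M(p^{s+t}) \geq \frac{s t^2}{2} - \frac{t^3}{3} - O(s^2 \log s),
\]
where the implied constant is independent of $s$ and $t$.
\end{lemma}

\begin{proof}
For $a \geq 1$, Table~\ref{table:generators} contains at least $a$ polynomial
generators of weight $p^a$.  Their degrees lie between $p^{a+t}$ and
$2p^{a+t}$, because $p^t \leq q-2$ and $q = 2p^t$.  Choose $a$ of them for
each $a$ with $s-t+4 \leq a \leq s$.  Let $N \leq s^2$ be the total number of
chosen generators.  Each has degree at least $p^{s+4} \geq 12W$.  By
Lemma~\ref{lem:Phi}, the monomials in these generators have linearly
independent images in $H_* \Phi_{6W}$.

Consider the monomials in which every chosen generator of weight $p^a$ has
exponent at most $p^{s-a}/2N$.  They have degree at most
$p^{s+t} \leq W(q-2)$.  By Proposition~\ref{prop:subquotient},
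$R_M(p^{s+t})$ is at least the number of these monomials.  There are at
least $p^{s-a}/2N$ choices for each exponent, counting zero.  So
\[
\log_p R_M(p^{s+t}) \geq \sum_{a=s-t+4}^{s} a(s-a) - N \log_p (2N).
\]
The sum equals $\sum_{e=0}^{t-4} (s-e)e = st^2/2 - t^3/3 + O(s^2)$.
\end{proof}

\begin{thm}
\label{thm:main}
Let $p$ be any prime, and let $X$ be a non-zero finite $p$-local spectrum.
Then
\[
\log_p R_X(n) \geq \frac{2}{75} (\log_p n)^3
 - O\bigl((\log n)^2 \log\log n\bigr).
\]
Moreover, $\log R_X(n) = \Theta((\log n)^3)$.
\end{thm}

\begin{proof}
Suspending $X$ shifts $n$ by a constant, so we may assume that $X$ is
$0$-connective with $H_0 X \neq 0$.  Let
\[
L = \lfloor \log_p n \rfloor, \qquad t = \lfloor 2L/5 \rfloor, \qquad
s = L - t, \qquad W = p^s.
\]
For large $n$, we have $s \geq t \geq 4$, and the homology of $X$ vanishes
above degree $W$.  Lemma~\ref{lem:count} gives
\[
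\log_p R_M(n) \geq
\left( \frac{6}{125} - \frac{8}{375} \right) L^3 - O(L^2 \log L)
= \frac{2}{75} L^3 - O(L^2 \log L).
\]

The dual Steenrod algebra $H_* H$ has $O(L)$ algebra generators in degrees at
most $n$, so its total dimension in these degrees is $p^{O(L^2)}$.  Both
$H_* F$ and $H_* y(t)$ embed in $H_* H$, the latter by
Proposition~\ref{prop:Thom}.  Hence $H_*(F \wedge y(t))$ also has total
dimension $p^{O(L^2)}$ in degrees at most $n$, uniformly in $t$ and $W$.
Lemma~\ref{lem:cells} with $Z = F \wedge y(t)$ now gives
\[
\log_p R_X(n) \geq \log_p R_M(n) - O(L^2).
\]
This proves the lower bound.

For the upper bound, Lemma~\ref{lem:cells} shows that $R_X(n)$ is at most a
constant multiple of $R_S(n)$.  Finally,
$\log R_S(n) = O((\log n)^3)$ by \cite{Bur22}.
\end{proof}

\begin{cor}
\label{cor:orders}
Fix a prime $p$.
\begin{enumerate}
\item The logarithm of the product of the orders of the $p$-primary stable
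stems in dimensions $1$ through $n$ grows faster than every power of $n$.
\item Let $\epsilon > 0$.  For infinitely many $d$, both the $d$-th stable
stem and the group $\Theta_d$ of homotopy $d$-spheres have $p$-rank at least
$p^{(2/75 - \epsilon)(\log_p d)^3}$.
\end{enumerate}
\end{cor}

\begin{proof}
A finite abelian $p$-group of rank $r$ has order at least $p^r$, so the first
claim follows from Theorem~\ref{thm:main}.

For the second claim, some stem of dimension $d \leq n$ has rank at least
$R(n)/(n+1)$.  These dimensions $d$ tend to infinity with $n$.  For
$d \geq 5$, Kervaire and Milnor \cite{KM63} construct a map from $\Theta_d$
to the cokernel of the $J$-homomorphism whose image has index at most two.
The image of $J$ is cyclic, so the $p$-r```

```latex
ank of $\Theta_d$ is at least $\rank \pi_d S - 2$.
\end{proof}

\begin{remark}
The range of Remark~\ref{rem:collapse} corresponds to the choice $s = t$ in
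Lemma~\ref{lem:count}, which yields the constant $1/48$.  Smashing with $F$
permits $s > t$, at the cost of the generators of weight less than about
$p^{s-t}$.  For fixed $s+t$, the expression $st^2/2 - t^3/3$ is largest when
$s : t = 3 : 2$.  This is the source of the constant $2/75$.
\end{remark}

\begin{remark}
Lemma~\ref{lem:cells} does not record which stems carry the rank, so our
argument gives no lower bound for a prescribed stem.  It also leaves open
whether $\log_p R(n)/(\log_p n)^3$ converges, and whether $2/75$ can be
increased.
\end{remark}

\end{document}
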